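\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\title[Metastability of the Dobrushin interface]{Metastability of the
Dobrushin interface: from the Glauber dynamics to a simple random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Glauber dynamics of the Ising model in dimension
$d\ge3$, at a fixed low temperature, in a box with periodic lateral
boundary conditions, plus spins at the bottom and minus spins at the
top. We prove that, as the (even) side $L$ of the box diverges, the
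height of the interface converges to a simple symmetric random walk on
$\bb Z$ in a time-scale $\exp\{(4\beta+O(1))L^{d-2}\}$. We also
identify, in total variation, the law of the entire configuration in
this time-scale.
\end{abstract}

\maketitle

\section{Introduction}

In dimension $d\ge3$ and at low temperature, a horizontal interface
between the two phases of the Ising model is rigid. This was
discovered by Dobrushin \cite{Dob}, and the equilibrium properties of
the interface are by now known in great detail \cite{vB,SV,GL1}.

Much less is known about its motion. If the lateral boundary
conditions are periodic, nothing attaches the interface to a
particular plane. According to the classical theory of crystal growth
\cite{BCF}, it should move by nucleating one layer at a time. In the
absence of an external field, its height is thus expected to perform
a simple random walk; see \cite{MT} for a numerical study of the
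diffusion of the interface. We prove here that this picture is
correct.

\head{The model.} Fix $d\ge3$ and let $L\ge4$ be even. Let
$\bb T=(\bb Z/L\bb Z)^{d-1}$ and
$\Lambda=\bb T\times\{-L+1,\dots,L\}$. The set $\bb T\times\{z\}$ is
called the layer $z$. Denote by $\Omega$ the set of configurations
$\sigma:\bb T\times\bb Z\to\{-1,1\}$ equal to $1$ on the layers
$z\le-L$ and to $-1$ on the layers $z>L$. A nearest-neighbor edge is
\emph{broken} if the spins at its endpoints differ. Let $\bb H(\sigma)$
be the number of broken edges. The Gibbs measure at inverse
temperature $\beta$ is the probability measure $\mu$ on $\Omega$
proportional to $e^{-2\beta\bb H}$.

The Glauber dynamics is the Markov chain $\sigma(t)$ with generator
\[
(\mc Lf)(\sigma)=\sum_{v\in\Lambda}
\frac{\mu(\sigma^v)}{\mu(\sigma)+\mu(\sigma^v)}\,
\{f(\sigma^v)-f(\sigma)\}\;,
\]
where $\sigma^v$ is the configuration $\sigma$ flipped at $v$. It is
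reversible with respect to $\mu$.

\head{The height.} Let $m_z(\sigma)\in[-1,1]$ be the average spin in
the layer $z$. The height of the interface is
\[
X(\sigma)=\frac12\sum_{z=-L+1}^{L}\operatorname{sgn}m_z(\sigma)\;,
\]
where $\operatorname{sgn}0=0$. Thus $X(\sigma)=k$ if the layers
$z\le k$ have a majority of plus spins and the other ones a majority
of minus spins. A band of plus spins which winds around a layer is
bounded by two steps, each made of $L^{d-2}$ broken edges. This
suggests that the height changes in a time of order
$\exp\{4\beta L^{d-2}\}$.

\head{Earlier work.} The dynamics of rigid interfaces has been
examined mostly in the solid-on-solid approximation. Cesi and
Martinelli \cite{CM}, Caputo, Lubetzky, Martinelli, Sly and Toninelli
\cite{CLMST}, and Gheissari and Lubetzky \cite{GL2} obtained
exponential bounds for mixing times and for transition times between
consecutive heights above a wall. These are the results closest to
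ours. They determine the order of the logarithm of these times, but
not a limit process. For a one-dimensional surface, which is rough,
the time-scale is polynomial \cite{Pos}.

Markovian descriptions of lattice spin systems in growing volumes have
been derived when the temperature vanishes as the volume increases
\cite{GoL,KS}, and a general criterion for countably many wells is
given in \cite{KL}. At fixed temperature, relaxation inside the plus
phase has been studied in \cite{GSi,GG}, where the extremality of this
phase for the stochastic order is essential. To our knowledge, no
scaling limit was known at a fixed temperature for the motion of a
rigid interface, even in the solid-on-solid approximation.

\head{Loss of memory.} Each height determines a well, and the first
task is to show that the chain forgets its starting point before it
leaves a well. We join two independent samples by a canonical path
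\cite{JS} which exchanges their disagreement clusters one after the
other. The exchange of disagreement clusters goes back to van den Berg
\cite{vdB}, and it has recently been used by Galanis and
\v Stefankovi\v c \cite{GS} to prove weak Poincar\'e inequalities at
low temperature. In our setting a flat island of diameter $R$ has a
boundary of size $R^{d-1}$, while its energy is only of order
$R^{d-2}$. We therefore measure clusters by their vertical sections.
The only equilibrium input is a Peierls bound for horizontal edges,
which we derive from reflection positivity in the horizontal
directions, following an idea of Shlosman and Vignaud \cite{SV}.

\head{Absence of long jumps.} The second task is to show that the
interface does not skip a height. Energy barriers alone do not rule
this out, since an island may grow in one layer while the last hole
of the layer below closes. We use the monotonicity of the dynamics and
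the four functions inequality \cite{AD} to prove that crossing two
barriers in quick succession costs the product of the two
probabilities. The chain thus remains between the barriers long enough
to lose its memory. Monotonicity also shows that the jump rates do not
depend on the height, so that they never have to be computed.

\section{Notation and Results}
\label{sec2}

Throughout the article,
\[
N=L^{d-1}\;,\qquad A=L^{d-2}\;,\qquad \eta=\beta^{-1/2}\;.
\]
We write $\mu[f]$ for the expectation of $f$, $P_t$ for the semigroup
of the chain, and $\bb P_\nu$, $\bb P_\sigma$ for its law starting from
a measure $\nu$ or from a configuration $\sigma$.

\head{Contours.} An edge is horizontal if it lies in a layer. Two
horizontal edges are adjacent if they are sides of the same unit
square of a layer. The \emph{contours} of $\sigma$ are the connected
components of the set of broken horizontal edges. A \emph{disc} is a
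connected set $\gamma$ of fewer than $A$ horizontal edges which is the
edge boundary, within its layer, of a set of sites. This set is
determined up to taking its complement in the layer. The smaller of
the two is called the interior of $\gamma$ and is denoted by
$\bar\gamma$. By Lemma \ref{lgeo}, every contour with fewer than $A$
edges is a disc, and $|\bar\gamma|\le L|\gamma|/4$.

A contour is long if $|\gamma|>\log L$, and short otherwise. Let
$\lambda(\sigma)$ be the total number of edges in long contours, and
let $a_z(\sigma)$ be the sum of $|\bar\gamma|$ over the short contours
of the layer $z$.

\head{The wells.} A configuration is \emph{regular} if
$\lambda\le\eta A$ and $a_z\le e^{-\beta}N$ for all $z$. In this case
the spin is constant in each layer outside the interiors of the
contours. For $\beta$ large these interiors cover at most $\eta N/2$
sites of the layer, so that $|m_z|\ge1-\eta$. For $|k|\le L$, let
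\[
\mc E^k=\{\sigma\text{ regular}:\ m_z>0\text{ for }z\le k,\
m_z<0\text{ for }z>k\}\;,\qquad
\Delta=\Omega\setminus\bigcup_k\mc E^k\;.
\]
Set $\pi_k=\mu(\mc E^k)$ and $\mu^k=\mu(\,\cdot\,|\,\mc E^k)$. The map
$\sigma(x,z)\mapsto-\sigma(x,1-z)$ preserves the dynamics and sends
$\mc E^k$ to $\mc E^{-k}$.

\head{The time-scale.} Let $Z(t)$ be the random walk on $\bb Z$ which
jumps to each neighbor at rate $1/2$, and let $\mathbf P_k$ be its law
starting from $k$. Let $u_L(t)=\bb P_{\mu^0}[\sigma(t)\in\mc E^0]$. By
reversibility, $u_L$ decreases strictly from $1$ to $\pi_0$, and
$\pi_0\le1/2$ for $L$ large by Lemma \ref{lweights}. We may thus define
$t_0$ and $\theta_L$ by
\begin{equation}
\label{theta}
\mathbf P_0[Z(t_0)=0]=\frac{99}{100}=u_L(t_0\theta_L)\;.
\end{equation}
Let $\xi(t)=\sigma(t\theta_L)$ and $X_L(t)=X(\xi(t))$.

\head{Convergence of the height.} A sequence of probability measures
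$\nu_L$ on $\Omega$ is said to \emph{start at height} $k\in\bb Z$ if
\[
\nu_L(X=k)=1\quad\text{and}\quad
\nu_L(\sigma)\le e^{A}\mu(\sigma)\ \text{ for all }\sigma\;.
\]
By Lemma \ref{lweights}, both $\mu^k$ and $\mu(\,\cdot\,|\,X=k)$ have
this property for $L$ large.

\begin{theorem}
\label{t1}
Let $d\ge3$. There exist constants $\beta_0$ and $C_0$, depending only
on $d$, such that the following holds for every $\beta\ge\beta_0$. For
all large even $L$,
\begin{equation}
\label{scale}
e^{(4\beta-C_0)L^{d-2}}\le\theta_L\le e^{(4\beta+C_0)L^{d-2}}\;.
\end{equation}
If $\nu_L$ starts at height $k$, the finite-dimensional distributions
of $X_L$ under $\bb P_{\nu_L}$ converge to those of $Z$ under
$\mathbf P_k$.
\end{theorem}

\head{Convergence of the state and of the trace.} The height
oscillates while a layer is half filled. A statement about paths
therefore requires the removal of these short periods. As in Beltr\'an
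and Landim \cite{BL}, we use the trace $\xi^{\mc G}$ of $\xi$ on a set
$\mc G$, obtained by deleting the time spent outside $\mc G$. The
formulation of metastability in terms of finite-dimensional
distributions and of mixtures of conditioned measures, used in Theorem
\ref{t1} and in (a) below, is that of Landim, Loulakis and Mourragui
\cite{LLM}.

\begin{theorem}
\label{t2}
Let $\beta\ge\beta_0$, and let $\nu_L$ start at height $k$.
\begin{enumerate}
\item[(a)] For every $t>0$,
\[
\lim_{L\to\infty}\Big\|\,\bb P_{\nu_L}[\xi(t)\in\cdot\,]-
\sum_{|j|\le L}\mathbf P_k[Z(t)=j]\,\mu^j\Big\|_{\rm TV}=0\;.
\]
\item[(b)] There are sets $\mc G^j\subset\mc E^j$, independent of
$\nu_L$, whose union $\mc G$ satisfies
$\mu(\mc G^c)\le e^{-\sqrt\beta A/20}$, such that $X(\xi^{\mc G}(t))$
converges to $Z(t)$ in the Skorohod topology.
\end{enumerate}
\end{theorem}

In particular, the time needed to reach $\mc G\setminus\mc G^k$,
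divided by $\theta_L$, converges to a mean-one exponential variable.

\begin{remark}
The temperature does not depend on $L$. One expects
$L^{2-d}\log\theta_L$ to converge to twice the step free energy, but we
prove only \eqref{scale}. The parity of $L$ is needed for reflection
positivity. The bound on the density of $\nu_L$ excludes deterministic
initial configurations, such as the perfectly flat one.
\end{remark}

Section \ref{sec3} contains the equilibrium estimates. The loss of
memory and \eqref{scale} are established in Section \ref{sec4}, and
long jumps are excluded in Section \ref{sec5}. The two theorems are
proved in Sections \ref{sec6} and \ref{sec7}. The appendix, which does
not depend on these sections, states the results we quote and proves
the basic facts on contours.

The letter $C$ denotes constants which depend only on $d$. We always
assume that $\beta$ is large in terms of $d$, and that $L$ is large in
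terms of $d$, $\beta$ and of any height which has been fixed. Since
$A\ge L$, factors which are polynomial in $L$ are bounded by $e^A$,
even if they depend on $\beta$.

\section{Equilibrium estimates}
\label{sec3}

We estimate in this section the measure of the barriers, the size of
the disagreement clusters and the weights of the wells. By Lemma
\ref{lchess}, for every set $F$ of horizontal edges,
\begin{equation}
\label{peierls}
\mu(\text{all edges of $F$ are broken})\le\varrho^{|F|}\;,\qquad
\varrho=Ce^{-2\beta}\;.
\end{equation}

Let $\mc B$ be the set of configurations such that $|m_z|\le\eta$ for
some $z$. Let $\mc N$ be the set of configurations in which either two
different layers satisfy $|m_z|\le2/3$, or some layer satisfies
$m_z=0$, $m_{z-1}<-2/3$ and $m_{z+1}<-2/3$.

\begin{lemma}
\label{lbarrier}
We have
\[
\mu(\Delta)\le e^{-\sqrt\beta A}\;,\qquad
\mu(\mc B)\le e^{-(4\beta-C)A}\;,\qquad
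\mu(\mc N)\le e^{-4.3\,\beta A}\;.
\]
\end{lemma}

\begin{proof}
Distinct contours are disjoint. Expanding the product and using
\eqref{peierls}, we obtain that for every function $\varphi\ge0$ on
connected sets of horizontal edges,
\[
\mu\Big[\prod_{\gamma\text{ contour}}(1+\varphi(\gamma))\Big]\le
\exp\Big\{\sum_\gamma\varphi(\gamma)\varrho^{|\gamma|}\Big\}\;.
\]
At most $C^n$ connected sets of $n$ edges contain a given edge. Take
$\varphi(\gamma)=e^{(2\beta-C_1)|\gamma|}\one\{|\gamma|>\log L\}$. If
$C_1=C_1(d)$ is large, the sum is at most
$CL^d\sum_{n>\log L}(Ce^{-C_1})^n\le\log2$. Hence
\begin{equation}
\label{long}
\mu(\lambda\ge n)\le2e^{-(2\beta-C_1)n}\;.
\end{equation}
Next, let $s=1/[C(\log L)^{d-1}]$, so that $s|\bar\gamma|\le1$ for all
discs with at most $\log L$ edges. Take
$\varphi(\gamma)=e^{s|\bar\gamma|}-1\le2s|\bar\gamma|$ for such discs
in the layer $z$, and $\varphi=0$ otherwise. By Lemma \ref{lgeo},
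$\mu[e^{sa_z}]\le e^{CsN\varrho}$. As $C\varrho\le e^{-\beta}/2$ and
$N=AL$,
\begin{equation}
\label{short}
\mu\big(\max_za_z>e^{-\beta}N\big)\le2L\exp\{-se^{-\beta}N/2\}
\le e^{-A\sqrt L}\;.
\end{equation}

Suppose that $\max_za_z\le e^{-\beta}N$. Flip successively the
interiors of all short contours. This changes each $m_z$ by at most
$2e^{-\beta}$ and leaves only the long contours. By the isoperimetric
inequality \eqref{iso},
\[
\lambda\ge2A\sum_z\big\{1-(|m_z|+2e^{-\beta})^2\big\}_+\;.
\]
The right-hand side is at least $2(1-4/\beta)A$ on $\mc B$, and at
least $2.2\,A$ if two layers satisfy $|m_z|\le2/3$. In view of
\eqref{long} and \eqref{short}, this takes care of $\mc B$ and of the
first part of $\mc N$.

In the second part of $\mc N$, at least $N/6$ columns display the spins
$-,+,-$ in the layers $z-1,z,z+1$. Delete the layer $z$ and move the
layers above it down by one unit. This map is at most $2^N$-to-one and
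lowers $\bb H$ by at least $N/3$. The measure of this part is thus at
most $2L\,2^Ne^{-2\beta N/3}$.

Finally, \eqref{long} and \eqref{short} bound the measure of the
irregular configurations by $3e^{-(2\beta-C_1)\eta A}$. A regular
configuration in $\Delta$ has an interval of negative layers lying
between two positive ones. Flipping all spins in these negative layers
lowers $\bb H$ by at least $2(1-2\eta)N\ge N$. Such configurations have
measure at most $4L^2e^{-2\beta N}$.
\end{proof}

Let $S$ be the vertical shift, $(S\sigma)(x,z)=\sigma(x,z-1)$. For two
regular configurations, or shifts of regular configurations, let
$V(\sigma,\sigma')$ be the union of the interiors of all their
contours. Let $K_z$ be the union of the connected components of
$V(\sigma,\sigma')$ which are within graph distance one of the layer
$z$. Denote by $\Pi_a$, $a\in\bb Z/L\bb Z$, the vertical section formed
by the sites whose first coordinate is $a$.

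\begin{lemma}
\label{lcluster}
Let $\sigma$, $\sigma'$ be independent with law $\mu$.
\begin{enumerate}
\item[(a)] For every $n\ge0$, the probability that both are regular
and that $|K_z\cap\Pi_a|>n$ for some layer $z$ of $\Lambda$ and some
$a$ is at most $e^{CA-\beta n}$.
\item[(b)] The probability that both are regular and that a connected
component of $V(\sigma,S\sigma')$ meets at least $L/2$ layers is at
most $e^{-L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof a disc carries a label which indicates one of the two
configurations. It is \emph{present} if it is a contour of that
configuration. By \eqref{peierls}, a given family of distinct discs is
present with probability at most $\varrho^{\sum|\gamma|}$.

Fix $z$ and $a$. A \emph{forest attached to} a set of sites $B$ is a
nonempty rooted forest whose vertices are distinct discs, with the
following properties. The interior of each root is within distance one
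of $B$. The interior of each other vertex is within distance one of
the interior of its parent. The interior of each vertex without
children meets $\Pi_a$. The size of the forest is the sum of $|\gamma|$
over its vertices.

Every present disc whose interior meets $K_z\cap\Pi_a$ is joined to
the layer $z$ by a chain of present discs with consecutive interiors
within distance one. Take a spanning forest of the union of these
chains and prune it until all its leaves meet $\Pi_a$. By Lemma
\ref{lgeo}, $|\bar\gamma\cap\Pi_a|\le|\gamma|$. Hence, if
$|K_z\cap\Pi_a|>n$, a forest of size larger than $n$, attached to the
layer $z$, is present.

To count these forests, let $\rho(v)$ be the distance from $v$ to
$\Pi_a$, and set
\[
w(B)=\sum_{v:\,{\rm dist}(v,B)\le1}e^{-\rho(v)}\;.
\]
If $B$ meets at most $\ell$ lines parallel to the first axis, then
$w(B)\le C\ell$. Thus $w\le CA$ for a layer and, by Lemma \ref{lgeo},
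\begin{equation}
\label{w}
w(\bar\gamma)\le C|\gamma|\;,\qquad
w(\bar\gamma)\le C^{|\gamma|}e^{-\rho(v)}\quad
\text{for all }v\in\bar\gamma\;.
\end{equation}
Let $W_r(B)$ be the sum of $\epsilon^{\,\rm size}$ over the forests
attached to $B$ with at most $r$ generations. We claim that
$W_r(B)\le e^{w(B)}-1$ for all $B$ if $\epsilon=\epsilon(d)>0$ is
small. This is clear for $r=0$. Decomposing a forest according to its
roots,
\[
1+W_{r+1}(B)\le\prod_{\gamma:\,{\rm dist}(\bar\gamma,B)\le1}
\Big(1+\epsilon^{|\gamma|}\big[\one\{\bar\gamma\cap\Pi_a\ne
\varnothing\}+W_r(\bar\gamma)\big]\Big)\;.
\]
By induction, the expression in square brackets is at most
$2w(\bar\gamma)e^{w(\bar\gamma)}$. By \eqref{w}, this is at most
$C^{|\gamma|}e^{-\rho(v)}$ for any $v\in\bar\gamma$. The logarithm of
the product is therefore bounded by
\[
\sum_{v:\,{\rm dist}(v,B)\le1}e^{-\rho(v)}
\sum_{\gamma:\,\bar\gamma\ni v}(C\epsilon)^{|\gamma|}\le w(B)\;,
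\]
which proves the claim. The probability that a forest of size larger
than $n$, attached to the layer $z$, is present is thus at most
$(\varrho/\epsilon)^ne^{CA}\le e^{CA-\beta n}$. A sum over $z$ and $a$
yields (a).

On the event described in (b), there is a chain of $L/2$ distinct
present discs with consecutive interiors within distance one. Summing
over the discs from the last one to the first one, and using Lemma
\ref{lgeo}, we bound its probability by
$CL^d\big(\sum_{n\ge1}n^{d-1}(C\varrho)^n\big)^{L/2}\le e^{-L}$.
\end{proof}

\begin{lemma}
\label{lweights}
We have $\pi_0\ge1/(3L)$, and $\pi_k/\pi_0\to1$ for every fixed $k$.
\end{lemma}

\begin{proof}
Let $0\le k\le L$, $\sigma\in\mc E^k$ and $\sigma'\in S^k\mc E^{-k}$.
Each layer of these configurations has at most $\eta N/2$ minority
spins. Hence $X(\sigma\wedge\sigma')=0$ and
$X(S^{-k}(\sigma\vee\sigma'))=0$. By \eqref{four},
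$\pi_k^2=\pi_k\pi_{-k}\le\mu(X=0)^2$, so that
$\pi_{\pm k}\le\pi_0+\mu(\Delta)$. Summing over $k$ gives the first
assertion.

Fix $i,j\in\bb Z$ and let $R=|i|+|j|+2$. For $\sigma\in\mc E^i$ and
$\sigma'\in\mc E^j$, let $U$ be the union of the connected components
of $\{v:\sigma(v)\ne(S\sigma')(v)\}$ which meet the layers $|z|\le R$.
Outside these layers, the disagreement set is contained in
$V(\sigma,S\sigma')$. By Lemma \ref{lcluster}(b), $U$ lies in the
layers $|z|\le L-2$, except for a set of pairs of measure at most
$e^{-L}$.

In this case, exchange $\sigma$ and $S\sigma'$ on $U$, and call the
result $(\zeta,S\zeta')$. Both $\zeta$ and $\zeta'$ belong to $\Omega$.
The exchange preserves the sum of the energies, because the two
configurations agree on the outer boundary of $U$. It is injective,
because it preserves $U$. The layers $|z|\le R$ are entirely exchanged
and the other ones keep their sign, so that $X(\zeta)=j+1$ and
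$X(\zeta')=i-1$. As $\mu(\Delta)\le e^{-L}$, we get
$\pi_i\pi_j\le\pi_{j+1}\pi_{i-1}+4e^{-L}$. The same bound for the pair
$(j+1,i-1)$ yields
\[
|\pi_i\pi_j-\pi_{i-1}\pi_{j+1}|\le4e^{-L}\;.
\]
The choice $i=j=0$ gives $\pi_1/\pi_0\to1$. The choice $i=k+1$, $j=0$
completes the proof by induction.
\end{proof}

\section{Loss of memory in the wells}
\label{sec4}

In this section we estimate $\theta_L$ and construct the sets
$\mc G^k$. Both steps rest on the next inequality, in which
$D(f)=-\mu[f\mc Lf]$ is the Dirichlet form.

\begin{lemma}
\label{lpath}
Let $j\in\{k-1,k\}$, $n\ge0$ and $f:\Omega\to[0,1]$. Then, uniformly
in $k$,
\[
\sum_{\sigma\in\mc E^j}\sum_{\sigma'\in\mc E^k}
\mu(\sigma)\mu(\sigma')[f(\sigma)-f(\sigma')]^2\le
e^{4\beta(k-j)A+CA+C\beta n}D(f)+e^{CA-\beta n}\;.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lcluster}(a), it is enough to consider the pairs such
that $|K_z\cap\Pi_a|\le n$ for all $z$, $a$. Identify $\bb Z/L\bb Z$
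with $\{0,\dots,L-1\}$, and order the sites $(x_1,\dots,x_{d-1},z)$
lexicographically. Order the connected components of
$U=\{v:\sigma(v)\ne\sigma'(v)\}$ according to their least element. We
go from $\sigma$ to $\sigma'$ by treating the components one after the
other, flipping the sites of each one in increasing order.

Consider a step $\zeta\to\zeta^v$ of this path. Let $U^-$ be the set
of sites already flipped, and let $\zeta'$ be equal to $\sigma$ on
$U^-$ and to $\sigma'$ elsewhere. The triple $(\zeta,v,\zeta')$
determines $U$, which is the set where $\zeta$ and $\zeta'$ differ. It
therefore determines $U^-$ and the pair $(\sigma,\sigma')$.

Only the edges between $U^-$ and $U\setminus U^-$ contribute to
$\bb H(\zeta)+\bb H(\zeta')-\bb H(\sigma)-\bb H(\sigma')$. Such an edge
lies in the component $U_v$ of $v$, and its endpoints satisfy
$u<v\le u'$. One of them thus belongs to $\Pi_{v_1}\cup\Pi_0$, and both
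belong to a union of six sections which depends only on $v$.

If $j=k$, then $U\subset V(\sigma,\sigma')$, so that $U_v$ is contained
in some $K_z$. There are then at most $Cn$ contributing edges, and we
set $F_v=\varnothing$.

If $j=k-1$, then $U$ is contained in the union of $V(\sigma,\sigma')$
and the layer $k$. Hence $U_v$ is contained in some $K_z$, or in the
union of $K_k$ and the layer $k$. All contributing edges, except at
most $Cn$, belong to the set $F_v$ of edges $\{u,u'\}$ of the layer $k$
such that $u<v\le u'$. A line parallel to the $i$-th axis contains at
most two edges of $F_v$, and it contains none unless its first $i-1$
coordinates are those of $v$. Therefore
$|F_v|\le2\sum_{i=1}^{d-1}L^{d-1-i}\le2A(1+2/L)$.

In both cases, if $b_F$ denotes the number of broken edges in $F$,
\[
\mu(\sigma)\mu(\sigma')\le e^{C\beta n+2\beta|F_v|}\,\mu(\zeta)\,
\mu(\zeta')\,e^{2\beta b_{F_v}(\zeta')}\;.
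\]
Apply the Cauchy--Schwarz inequality along the path, and sum over
$\zeta'$ with the help of Lemma \ref{lchess}. The contribution of the
pairs under consideration is at most
\[
|\Lambda|\,e^{C\beta n}\sum_{\zeta,v}(Ce^{2\beta})^{|F_v|}
\mu(\zeta)[f(\zeta^v)-f(\zeta)]^2\;.
\]
The lemma follows, since the flip rates are at least
$(1+e^{4d\beta})^{-1}$.
\end{proof}

We use two elementary facts. By the spectral theorem, for
$\varphi:\Omega\to[0,1]$,
\begin{equation}
\label{spectral}
D(P_t\varphi)\le1/t\;,\qquad\|\partial_tP_t\varphi\|\le1/t\;,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\mu)$. Moreover, the stationary
chain jumps to a given configuration $\zeta$ at most
$|\Lambda|\mu(\zeta)$ times per unit of time, on average. Hence, if
$H_{\mc A}$ is the hitting time of a set $\mc A$ by $\sigma(t)$,
\begin{equation}
\label{hit}
\bb P_\mu[H_{\mc A}\le t]\le(1+|\Lambda|t)\,\mu(\mc A)\;.
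\end{equation}

\begin{proof}[\bf Proof of \eqref{scale}]
The height cannot change before the chain visits $\mc B$. By
\eqref{theta}, \eqref{hit} and Lemma \ref{lweights},
\[
\frac1{100}\le3L\big\{\mu(\Delta)+(1+|\Lambda|t_0\theta_L)
\mu(\mc B)\big\}\;.
\]
The lower bound follows from Lemma \ref{lbarrier}.

For the upper bound, let $f=P_{t_0\theta_L}\one_{\mc E^0}$. Then
$\mu^0[f]=0.99$ and, by reversibility, $\mu^1[f]\le0.01\,\pi_0/\pi_1$.
By Jensen's inequality and Lemma \ref{lweights}, the left-hand side in
Lemma \ref{lpath}, with $j=0$ and $k=1$, is at least $L^{-3}$. Choose
$n=C_2A/\beta$, where $C_2=C_2(d)$ is so large that the last term of
that lemma is at most $e^{-A}$. By \eqref{spectral},
$L^{-3}/2\le e^{(4\beta+C)A}/(t_0\theta_L)$.
\end{proof}

Set $T=e^{(4\beta+C_0+1)A}$, so that $T/\theta_L\to\infty$. Let
$\mc G^k$ be the set of configurations $\sigma\in\mc E^k$ such that
\begin{equation}
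\label{good}
\sup_{0\le t\le T}\ \sum_{j\in\frac12\bb Z}\Big|\,
\bb P_\sigma[X(\sigma(t))=j]-\bb P_{\mu^k}[X(\sigma(t))=j]\,\Big|
\le\frac1L\;,
\end{equation}
and let $\mc G=\bigcup_k\mc G^k$.

\begin{proposition}
\label{pgood}
We have $\mu(\mc G^c)\le e^{-\sqrt\beta A/20}$.
\end{proposition}

\begin{proof}
Let $|k|\le L$, $\varphi:\Omega\to[0,1]$, and
$g_t=\one_{\mc E^k}\{P_t\varphi-\mu^k[P_t\varphi]\}$. Apply Lemma
\ref{lpath} to $P_t\varphi$, with $j=k$ and $n=\eta A$. The left-hand
side is $2\pi_k\|g_t\|^2\ge\|g_t\|^4$. By \eqref{spectral}, the
right-hand side is at most $e^{-\sqrt\beta A/2}$ if
$t\ge T_-:=e^{\beta A}$. Thus
\begin{equation}
\label{flat}
\|g_t\|\le e^{-\sqrt\beta A/8}\quad\text{for }t\ge T_-\;.
\end{equation}
As $g_t$ is an orthogonal projection of $P_t\varphi$, we have
$\|\partial_tg_t\|\le1/t$. Therefore
\[
\mu\Big[\sup_{T_-\le t\le T}g_t^2\Big]\le
\|g_{T_-}\|^2+2\int_{T_-}^T\|g_t\|\,\frac{dt}t\le
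e^{-\sqrt\beta A/9}\;.
\]

Take now $\varphi=\one\{X=j\}$, which is constant on $\mc E^k$, and let
$\psi(\sigma)=\bb P_\sigma[H_{\mc B}\le T_-]$. For $t\le T_-$ we have
$|P_t\varphi-\varphi|\le\psi$, so that
$|g_t|\le\one_{\mc E^k}\{\psi+\mu^k[\psi]\}$. By \eqref{hit} and Lemma
\ref{lbarrier}, $\mu[\psi]\le e^{-2\beta A}$. Altogether,
$\mu[\sup_{t\le T}|g_t|]\le2e^{-\sqrt\beta A/18}$. It remains to sum
over $j$ and $k$, to apply Markov's inequality and to add
$\mu(\Delta)$.
\end{proof}

\section{The jumps of the interface}
\label{sec5}

This section contains the two consequences of monotonicity on which
the identification of the limit relies. For $k\in\bb Z$, let $\mc S_k$
be the event that there are times $t<t'\le T$ with the following two
properties. One of the configurations $\sigma(t)$, $\sigma(t')$ belongs
to $\bigcup_{i<k}\mc E^i$ and the other one to $\bigcup_{i>k}\mc E^i$.
The chain does not visit $\mc G^k$ during $[t,t']$.

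\begin{proposition}
\label{pskip}
For every fixed $k$, $\bb P_\mu[\mc S_k]\le e^{-2A}$.
\end{proposition}

\begin{proof}
By reversibility, at the cost of a factor $2$ we may suppose that
$\sigma(t)$ is in the lower well. By \eqref{hit} and Lemma
\ref{lbarrier}, $\bb P_\mu[H_{\mc N}\le T]\le e^{-\beta A/5}$. We
consider a trajectory which avoids $\mc N$. Let
\begin{gather*}
\mc U=\{m_z\ge0\text{ for some }z>k\}\;,\\
\mc C=\{m_k=2/N,\text{ and }m_z<-2/3\text{ for all }z>k\}\;.
\end{gather*}
Since $N$ is even, each $m_z$ is a multiple of $2/N$, and it changes by
steps $\pm2/N$.

Let $t_2\in(t,t']$ be the first time after $t$ at which the chain is in
$\mc U$. At this time $m_z=0$ for one layer $z>k$, and the other layers
above $k$ are negative. As $\sigma(t_2)\notin\mc N$, all layers other
than $z$ satisfy $|m_\cdot|>2/3$, and the layers $z\pm1$ are not both
negative. This forces $m_k(\sigma(t_2))>2/3$.

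On the other hand, $m_k(\sigma(t))<0$. Let $t_1\in(t,t_2)$ be the last
time before $t_2$ at which $m_k$ jumps from $0$ to $2/N$. Then
$\sigma(t_1)\in\mc C$, because $\sigma(t_1)\notin\mc N\cup\mc U$. During
$[t_1,t_2)$ we have $m_k>0$ and $m_{k+1}<0$, so that $\mc E^k$ is the
only well the chain may visit. Hence it stays in $\mc G^c$ during this
interval.

Let $s=Te^{-\sqrt\beta A/40}$. By Proposition \ref{pgood}, the
probability that the chain spends a time larger than $s$ in $\mc G^c$
before $T$ is at most $T\mu(\mc G^c)/s\le e^{-\sqrt\beta A/40}$. If this
does not happen, then $t_2-t_1\le s$. A jump to $\mc C$ is then
followed, within time $s$, by a visit to $\mc U$. The expected number
of such jumps before $T$ is at most
\begin{equation}
\label{double}
|\Lambda|\,T\,\mu[h\one_{\mc C}]\;,\qquad\text{where }
h(\sigma)=\bb P_\sigma[H_{\mc U}\le s]\;.
\end{equation}

The function $h$ is increasing, because the set $\mc U$ is increasing
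and the dynamics is monotone. Let $\sigma\in\mc C$ and
$\sigma'\in\mc E^k$. Then $|m_k(\sigma\wedge\sigma')|\le\eta$, and
$m_z(\sigma\vee\sigma')\le-2/3+\eta<0$ for all $z>k$. We may therefore
apply \eqref{four}, with $j=0$, to the functions $h\one_{\mc C}$,
$\one_{\mc E^k}$, $\one_{\mc B}$ and $h\one_{\mc U^c}$. This gives
\[
\pi_k\,\mu[h\one_{\mc C}]\le\mu(\mc B)\,\mu[h\one_{\mc U^c}]\;.
\]
A chain which enters $\mc U$ visits $\mc B$. By \eqref{hit},
$\mu[h\one_{\mc U^c}]\le2|\Lambda|s\,\mu(\mc B)$. By Lemmas
\ref{lbarrier} and \ref{lweights}, the expression in \eqref{double} is
bounded by
\[
\frac{2|\Lambda|^2}{\pi_k}\,\{T\mu(\mc B)\}^2\,e^{-\sqrt\beta A/40}
\le e^{(C-\sqrt\beta/40)A}\;.
\]
Since $C$ does not depend on $\beta$, the proposition follows.
\end{proof}

For $j,k\in\bb Z$, define
\[
p_t(j,k)=\bb P_{\mu^j}[X_L(t)=k]\;,\qquad
p^\pm_t(j)=\bb P_{\mu^j}\big[\pm(X_L(t)-j)>0\big]\;.
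\]

\begin{lemma}
\label{lmono}
For every fixed $k$, uniformly in $t\ge0$ as $L\to\infty$,
\[
p^+_t(k+1)\le p^+_t(k)+o(1)\;,\qquad p^-_t(k)\le p^-_t(k+1)+o(1)\;.
\]
\end{lemma}

\begin{proof}
Define $g$ on $\Omega$ and $g'$ on $S\Omega$ by
\[
g(\sigma)=\bb P_\sigma[X_L(t)>k+1]\;,\qquad
g'(S\sigma)=\bb P_\sigma[X_L(t)>k]\;.
\]
If $\zeta,\zeta'\in\Omega$ and $\zeta\le S\zeta'$, then
$X(\zeta)\le X(\zeta')+1$. The monotone coupling of the dynamics on
$\Omega$ and $S\Omega$ thus shows that $g(\sigma)\le g'(\sigma')$
whenever $\sigma\le\sigma'$. In particular, for all $\sigma\in\Omega$
and $\sigma'\in S\Omega$,
\[
g(\sigma)\,\{1-g'(\sigma')\}\le
\{1-g(\sigma\wedge\sigma')\}\,g'(\sigma\vee\sigma')\;.
\]
If $\sigma\in\mc E^{k+1}$ and $\sigma'\in S\mc E^k$, then
$X(\sigma\wedge\sigma')=k+1$ and $X(S^{-1}(\sigma\vee\sigma'))=k$. Write
$a=p^+_t(k+1)$ and $b=p^+_t(k)$. By \eqref{four} with $j=1$,
\[
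\pi_{k+1}\,a\;\pi_k\,(1-b)\le
\{\pi_{k+1}(1-a)+\mu(\Delta)\}\,\{\pi_kb+\mu(\Delta)\}\;.
\]
By Lemmas \ref{lbarrier} and \ref{lweights}, $a\le b+o(1)$. The second
inequality follows from the identity $p^-_t(k)=p^+_t(-k)$.
\end{proof}

\section{Convergence of the height}
\label{sec6}

We complete here the proof of Theorem \ref{t1}. Suppose that the
initial law is bounded by $e^A\mu$, as is the case for $\mu^j$ when $j$
is fixed. Propositions \ref{pgood} and \ref{pskip}, and the definition
\eqref{good}, give the following properties on bounded time intervals.
\begin{enumerate}
\item[({\bf P1})] The probability that $\xi(t)\notin\mc G$ vanishes,
uniformly in $t$.
\item[({\bf P2})] For each fixed $k$, with probability tending to one,
$\xi$ visits $\mc G^k$ whenever it travels between two wells on
opposite sides of $k$.
\item[({\bf P3})] If $\tau$ is a stopping time and
$\xi(\tau)\in\mc G^k$, the conditional law of $X_L(\tau+s)$ is within
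$1/L$, in total variation, of the law of $X_L(s)$ under
$\bb P_{\mu^k}$. The time $s$ may depend on the trajectory up to
$\tau$.
\end{enumerate}
By (P1), reversibility and Lemma \ref{lweights}, for fixed $j$, $k$
and uniformly in $t$,
\begin{equation}
\label{sym}
p_t(j,k)=p_t(k,j)+o(1)\;,\qquad p_t(0,0)=u_L(t\theta_L)+o(1)\;.
\end{equation}

Let
\[
q_k(t)=\limsup_{L\to\infty}\,\sup_{s\le t}\,\{1-p_s(k,k)\}\;,
\]
and note that $q_k=q_{-k}$. If $q_{k\pm1}(t)<1$, then, uniformly in
$s\le t$,
\begin{equation}
\label{nn}
p_s(k,k\pm1)\le p^\pm_s(k)\le
\frac{p_s(k,k\pm1)}{1-q_{k\pm1}(t)}+o(1)\;.
\end{equation}
Indeed, let $\alpha$ be the $\bb P_{\mu^k}$-probability that $\xi$ hits
$\mc G^{k\pm1}$ by time $s$. By (P1) and (P2),
$p^\pm_s(k)\le\alpha+o(1)$. By (P3) at the hitting time,
$p_s(k,k\pm1)\ge\alpha\{1-q_{k\pm1}(t)\}-o(1)$.

The next lemma shows that no height is left instantaneously in the
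limit.

\begin{lemma}
\label{lstable}
For every $k\in\bb Z$, $q_k(t)\to0$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
Let $k\ge1$ and write $1-p_s(k,k)=p^+_s(k)+p^-_s(k)$. Bound the first
term by Lemma \ref{lmono}, and the second one by \eqref{nn} and
\eqref{sym}. If $q_{k-1}(t)<1$, we obtain
\begin{equation}
\label{rec}
q_k(t)\le q_0(t)+\frac{q_{k-1}(t)}{1-q_{k-1}(t)}\;.
\end{equation}
It is thus enough to consider $k=0$. As $u_L$ decreases,
$q_0(t)=\limsup_L\{1-p_t(0,0)\}$ and $q_0(t_0)=0.01$. By \eqref{rec},
$q_1(t_0)\le0.03$.

Fix $t\le t_0$ and let $y=1-p_t(0,0)$. Suppose that $X_L(t)\ne0$ and
$X_L(2t)=0$. By (P1) and (P2), outside an event of vanishing
probability, $\xi$ visits $\mc G^1\cup\mc G^{-1}$ during $[t,2t]$. Apply
(P3) at the first such visit. On the event $X_L(t)=0$, apply it at
time $t$. This yields
\[
p_{2t}(0,0)\le(1-y)^2+0.03\,y+o(1)\le1-1.9\,y+o(1)\;.
\]
Hence $q_0(t)\le q_0(2t)/1.9$ for all $t\le t_0$, and the lemma follows
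by iteration.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
The bounds \eqref{scale} have been proved in Section \ref{sec4}. Let
$\delta$ range over $\{1/n:n\ge1\}$. From any sequence of values of $L$
we may extract a subsequence along which $p_\delta(i,j)$ and
$p^\pm_\delta(j)$ converge for all $\delta$, $i$, $j$. Denote the limits
by $\bar p_\delta(i,j)$ and $\bar p^{\,\pm}_\delta(j)$. It is enough to
prove the theorem along such a subsequence.

Write $x_\delta\sim y_\delta$ if $x_\delta=(1+o(1))y_\delta$ as
$\delta\to0$. By \eqref{sym}, \eqref{nn} and Lemma \ref{lstable},
\[
\bar p^{\,+}_\delta(j)\sim\bar p_\delta(j,j+1)=\bar p_\delta(j+1,j)
\sim\bar p^{\,-}_\delta(j+1)\;.
\]
By Lemma \ref{lmono}, the first term is non-increasing in $j$ and the
last one is non-decreasing. Hence, with $r_\delta=2\bar p_\delta(0,1)$,
for every fixed $j$,
\begin{equation}
\label{rates}
\bar p_\delta(j,j\pm1)\sim r_\delta/2\;,\qquad
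1-\bar p_\delta(j,j)\sim r_\delta\;.
\end{equation}
Moreover, $r_\delta\le2q_0(\delta)\to0$.

Let $Z_\delta$ be the discrete-time chain on $\bb Z$ with kernel
$\bar p_\delta$, the missing mass being sent to a cemetery. By (P1) and
(P3), for all integers $j_1,\dots,j_n$, with $j_0=k$,
\begin{equation}
\label{skeleton}
\lim_{L}\bb P_{\nu_L}[X_L(i\delta)=j_i,\ 1\le i\le n]=
\prod_{i=1}^n\bar p_\delta(j_{i-1},j_i)\;.
\end{equation}
For small $\delta$ we have $r_\delta>0$. Otherwise
$\bar p_\delta(0,0)=1$, and \eqref{skeleton} would give
$p_{n\delta}(0,0)\to1$ for all $n$, in contradiction with
\eqref{theta}. By \eqref{rates}, the process
$Z_\delta(\lfloor s/r_\delta\rfloor)$, $s\ge0$, converges in law to $Z$
as $\delta\to0$. Indeed, its holding times become exponential of mean
one, and its jumps become $\pm1$ with equal probabilities. In
particular, the probability that it reaches the cemetery in a bounded
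time vanishes.

We now identify $r_\delta$. Taking $\nu_L=\mu^0$ in \eqref{skeleton},
and using \eqref{sym},
\[
\lim_{\delta\to0}\limsup_L\Big|\,
u_L\big(\delta\lfloor s/r_\delta\rfloor\theta_L\big)-
\mathbf P_0[Z(s)=0]\,\Big|=0\;.
\]
Both $u_L$ and $s\mapsto\mathbf P_0[Z(s)=0]$ are strictly decreasing.
By \eqref{theta}, for small $\delta$ the time
$\delta\lfloor s/r_\delta\rfloor$ is smaller than $t_0$ if $s<t_0$, and
larger than $t_0$ if $s>t_0$. Thus $r_\delta\sim\delta$.

Let $t^\delta=\delta\lfloor t/\delta\rfloor$. We have shown that the
process $t\mapsto X_L(t^\delta)$ converges in law to $Z$ as $L\to\infty$
and then $\delta\to0$. By (P1) and (P3), for all $t\ge0$ and $R\ge1$,
\[
\limsup_L\bb P_{\nu_L}[X_L(t)\ne X_L(t^\delta)]\le
\limsup_L\bb P_{\nu_L}[\,|X_L(t^\delta)|>R\,]+
\max_{|j|\le R}q_j(\delta)\;.
\]
The right-hand side vanishes as $\delta\to0$ and then $R\to\infty$.
This proves the convergence of the finite-dimensional distributions.
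\end{proof}

\section{Convergence of the state and of the trace}
\label{sec7}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
We start with (a). Let $\varphi=e^{-A}d\nu_L/d\mu$, which takes values
in $[0,1]$. By reversibility, the law of $\xi(t)$ has density
$e^AP_{t\theta_L}\varphi$ with respect to $\mu$. By \eqref{scale} and
\eqref{flat}, its distance from
$\sum_j\bb P_{\nu_L}[\xi(t)\in\mc E^j]\,\mu^j$ is at most
\[
e^A\big\{(2L+1)e^{-\sqrt\beta A/8}+\mu(\Delta)\big\}\;,
\]
which vanishes. By Theorem \ref{t1} and (P1),
$\bb P_{\nu_L}[\xi(t)\in\mc E^j]\to\mathbf P_k[Z(t)=j]$ for each $j$.
The limits add up to one, so that the convergence holds in
$\ell^1(\bb Z)$. This proves (a).

We turn to (b), with the sets defined by \eqref{good}. By (P1), we may
suppose that $\xi(0)\in\mc G^k$. Let $Y(t)$ be the index of the last set
$\mc G^j$ visited by $\xi$ up to time $t$. By (P1) and Theorem \ref{t1},
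the finite-dimensional distributions of $Y$ converge to those of $Z$.
We claim that $Y$ is tight.

For $\sigma\in\mc G^j$, let $\tau$ be the hitting time of
$\mc G^{j-1}\cup\mc G^{j+1}$ by $\xi$. By (P3), at the times $\tau$
and $0$,
\[
\bb P_\sigma[\tau\le\delta]\,\{1-q_{j-1}(\delta)-q_{j+1}(\delta)\}
\le\bb P_\sigma[X_L(\delta)\ne j]+o(1)\le q_j(\delta)+o(1)\;,
\]
uniformly in $\sigma$. Fix an integer $R>|k|$. Let $Y^R$ be the process
which jumps from $j$ to $j\pm1$ when $\xi$ hits $\mc G^{j\pm1}$, and
which is stopped at $\pm R$. By the previous bound and Lemma
\ref{lstable}, the conditional probability, given the past, that one of
its holding times is shorter than $\delta$ vanishes uniformly as
$L\to\infty$ and then $\delta\to0$. Hence the number of jumps of $Y^R$
in a bounded interval is tight, and its jumps do not accumulate. As it
takes finitely many values, $Y^R$ is tight.

By (P2), with probability tending to one, $Y=Y^R$ on $[0,t]$ unless
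$Y^R$ reaches $\pm R$ by time $t$. If it does and $\delta$ is small,
then by (P3) we have $|X_L|=R$ at the next multiple of $\delta$ with
conditional probability at least $1/2$. The convergence of
$s\mapsto X_L(s^\delta)$ obtained in Section \ref{sec6} thus gives
\[
\limsup_{L\to\infty}\bb P_{\nu_L}[\,|Y^R(t)|=R\,]\le
2\,\mathbf P_k\Big[\sup_{s\le t+1}|Z(s)|\ge R\Big]\;.
\]
The right-hand side vanishes as $R\to\infty$, and the claim is proved.

Therefore $Y$ converges to $Z$ in the Skorohod topology. The process
$X(\xi^{\mc G}(\cdot))$ visits the same sequence of heights as $Y$.
Corresponding jump times differ by the time previously spent by $\xi$
in $\mc G^c$. By (P1), this time vanishes in probability on bounded
intervals, and (b) follows.
\end{proof}

\section{Appendix}

We state the three classical results used in the article, and we prove
the basic estimates on contours.

\head{Monotone coupling.} The heat-bath dynamics on $\Omega$ and on
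$S^j\Omega$, $j\ge0$, started from configurations $\sigma\le\sigma'$,
can be coupled so that they remain ordered at all times
\cite[Theorem III.1.5]{Lig}.

\head{The four functions inequality.} Ahlswede and Daykin \cite{AD}
proved the following. If nonnegative functions on a finite
distributive lattice satisfy
$g_1(x)g_2(y)\le g_3(x\wedge y)g_4(x\vee y)$ for all $x$, $y$, then
$\sum g_1\sum g_2\le\sum g_3\sum g_4$.

Let $j\ge0$, $\sigma\in\Omega$ and $\sigma'\in S^j\Omega$. Then
$\sigma\wedge\sigma'\in\Omega$, $\sigma\vee\sigma'\in S^j\Omega$ and,
edge by edge,
$\bb H(\sigma\wedge\sigma')+\bb H(\sigma\vee\sigma')\le
\bb H(\sigma)+\bb H(\sigma')$. Denote by $S^j\mu$ the image of $\mu$
under $S^j$. If nonnegative functions satisfy
$f_1(\sigma)f_2(\sigma')\le f_3(\sigma\wedge\sigma')
f_4(\sigma\vee\sigma')$ for all such pairs, it follows that
\begin{equation}
\label{four}
\mu[f_1]\;(S^j\mu)[f_2]\le\mu[f_3]\;(S^j\mu)[f_4]\;.
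\end{equation}

\head{The chessboard estimate.} Regard each column
$\sigma(x,\cdot)$ as a single spin at $x\in\bb T$. Since $L$ is even,
the reflection $x_i\mapsto2a-x_i$ fixes two hyperplanes of sites.
Given the spins on these hyperplanes, the two halves of the
configuration are independent, and their laws are mirror images. The
measure $\mu$ is therefore reflection positive.

Let $Q_x=(x+\{0,1\}^{d-1})\times\bb Z$. Let $f_x\ge0$ depend only on the
spins in $Q_x$, and let $f_{x,y}$ be its copy carried to $Q_y$ by
successive reflections. The chessboard estimate \cite{FILS},
\cite[Theorem 5.8]{Bis} asserts that
\begin{equation}
\label{chess}
\mu\Big[\prod_{x\in\bb T}f_x\Big]\le
\prod_{x\in\bb T}\mu\Big[\prod_{y\in\bb T}f_{x,y}\Big]^{1/N}\;.
\end{equation}

\begin{lemma}
\label{lchess}
Let $F$ be a set of horizontal edges of $\Lambda$, and let $b_F$ be the
number of broken edges in $F$. Then $\mu[e^{2\beta b_F}]\le C^{|F|}$.
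\end{lemma}

\begin{proof}
For a set $I$ of layers of $\Lambda$, let $b^I$ be the number of broken
horizontal edges in these layers. Delete these layers and move the
remaining ones down to close the gaps. The result $\hat\sigma$ belongs
to $\Omega$. The number of sign changes in a column does not increase
when entries are deleted, so that
$\bb H(\hat\sigma)\le\bb H(\sigma)-b^I(\sigma)$. As the map is at most
$2^{N|I|}$-to-one,
\[
\mu\big[e^{2\beta b^I}\big]\le2^{N|I|}\;.
\]

Each horizontal edge lies in exactly $\kappa=2^{d-2}$ of the sets
$Q_x$. Let $F(x)$ be the set of edges of $F$ which lie in $Q_x$, let
$I(x)$ be the set of their layers, and take
$f_x=\exp\{2\beta b_{F(x)}/\kappa\}$. Then $\prod_xf_x=e^{2\beta b_F}$
and $\prod_yf_{x,y}\le\exp\{2\beta b^{I(x)}\}$. By \eqref{chess},
$\mu[e^{2\beta b_F}]\le\prod_x2^{|I(x)|}\le2^{\kappa|F|}$.
\end{proof}

\head{The geometry of a layer.} Let $B\subset\bb T$ have $\alpha N$
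sites, and let $\partial B$ be its edge boundary. There are $A$ lines
parallel to each axis. On each one, the variance of $\one_B$ is at most
one eighth of the number of edges of $\partial B$ in the line. By the
tensorization of the variance,
\begin{equation}
\label{iso}
|\partial B|\ge8A\,\alpha(1-\alpha)=2A\,(1-m^2)\;,\qquad
m=2\alpha-1\;.
\end{equation}

\begin{lemma}
\label{lgeo}
Every contour with fewer than $A$ edges is a disc. The interior of a
disc $\gamma$ has at most $L|\gamma|/4$ sites and meets at most
$|\gamma|$ lines parallel to the first axis. Its diameter is at most
$C|\gamma|$. In particular, $|\bar\gamma|\le C|\gamma|^{d-1}$, and a
given site is in the interior of at most $C^n$ discs with $n$ edges.
\end{lemma}

\begin{proof}
A unit square has an even number of broken sides, and they all belong
to the same contour. Hence a contour $\gamma$ contains an even number
of sides of each unit square. If $|\gamma|<A$, in each direction some
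line avoids $\gamma$. These lines and the unit squares generate the
cycle space of $\bb T$ modulo $2$. Thus $\gamma$ meets every cycle in an
even number of edges, which means that it is an edge boundary.

The bound $|\bar\gamma|\le L|\gamma|/4$ follows from \eqref{iso} with
$\alpha\le1/2$. Consequently, at most $|\gamma|/4$ lines parallel to
the first axis are contained in $\bar\gamma$. Any other such line which
meets $\bar\gamma$ contains at least two edges of $\gamma$.

The bound on the diameter is trivial if $4|\gamma|>L$. Otherwise the
endpoints of the edges of $\gamma$ lie in a cube of side
$2|\gamma|\le L/2$. The complement of this cube in the layer is
connected and has more than $N/2$ sites, so that $\bar\gamma$ lies in
the cube. The last assertion follows, since at most $C^n$ connected
sets of $n$ edges contain a given edge.
\end{proof}

\end{document}
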